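\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{The set of reliability zeros and the hardness of approximating the reliability polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which complex numbers are zeros of all-terminal reliability polynomials. Apart from $1$, they are the reciprocals of the algebraic integers with no conjugate in $(-1,\infty)$. Each of them is a zero for a graph of treewidth at most three and, except for $-1$, for a simple graph. In particular the zeros are dense in the complex plane; it was open whether they are bounded.
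We also determine the unions of the activity loci and of the density loci of Bencs, Piombi and Regts. Finally, we show that approximating the reliability polynomial is \textsc{\#P}-hard at every non-real algebraic number, already for simple graphs that become planar when one vertex is deleted.
\end{abstract}
\maketitle

\section{Introduction}
Delete each edge of a connected graph\footnote{Graphs may have parallel edges. Loops do not affect reliability and are excluded.} $G=(V,E)$ independently with probability $p$. The probability that the remaining graph is connected is the \emph{(all-terminal) reliability polynomial}
\begin{equation}\label{eq:R}
R(G;p)=\sum_{\substack{A\subseteq E\\ (V,A)\text{ connected}}}(1-p)^{|A|}p^{|E|-|A|}.
\end{equation}
A \emph{reliability zero} is a complex zero of $R(G;p)$ for some connected graph $G$.

Brown and Colbourn~\cite{BC92} showed that real reliability zeros lie in $[-1,0)\cup\{1\}$ and that the complex ones are dense in the open unit disk $\DD$. They conjectured that none lies outside $\overline{\DD}$. Wagner~\cite{Wag00} confirmed this for series-parallel graphs, but Royle and Sokal~\cite{RS04} refuted it in general. Brown and Mol~\cite{BM17} found zeros of modulus about $1.11$, and bounded the modulus by $n-1$ for $2$-connected graphs on $n$ vertices.

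Bencs, Piombi and Regts~\cite{BPR25} related the zeros to the activity and density of a family of rational functions. They deduced that the zeros are dense near each point of the unit circle other than the roots of unity of order at most four, and that the zeros are either bounded or dense in $\C$. Which alternative holds was left open. They also proved that approximating $R(G;p)$ is \textsc{\#P}-hard, even for planar graphs, at algebraic $p\in\DD\setminus[0,1)$. Since then, Omar~\cite{Oma26} and Buys~\cite{Buy26} have shown that the real zeros of simple graphs are dense in $[-1,0]$, and Buys that their complex zeros are dense in $\DD$. Buys asked whether the zeros of simple graphs and of multigraphs have the same closure.

In this paper we determine the set of reliability zeros itself, and we extend hardness from the disk to all non-real algebraic parameters.

\subsection{Our contributions}
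By the \emph{conjugates} of an algebraic number we mean all complex roots of its minimal polynomial over $\Q$, including the number itself.

\begin{theorem}\label{thm:zeros}
A complex number $p\neq1$ is a reliability zero if and only if $p\ne0$ and $1/p$ is an algebraic integer with no conjugate in $(-1,\infty)$.

Every reliability zero is a zero for some graph of treewidth at most $3$. Every reliability zero other than $-1$ is a zero for some simple graph.
\end{theorem}

Necessity follows from~\cite{BC92}; the new part is sufficiency. Both supplements are best possible. Graphs of treewidth at most $2$ have their zeros in $\overline\DD$~\cite{Wag00}, and $-1$ is not a zero for any simple graph~\cite{BD20}. The theorem answers both questions above.

\begin{corollary}\label{cor:dense}
The reliability zeros of simple graphs of treewidth at most $3$ are dense in $\C$.
\end{corollary}
\begin{proof}
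The algebraic integers $a+bi$ with $a,b\in\ZZ[\sqrt2]$ and $b\neq0$ are dense in $\C$ and have no real conjugate. Hence the zeros of graphs of treewidth at most $3$ are dense. Subdividing all edges makes such a graph simple and keeps the bound on the treewidth. By Lemma~\ref{lem:operations}(c) below, it turns a zero $p$ into the zero $p/(2-p)$.
\end{proof}

Our second result requires some notions from~\cite{BPR25}. A \emph{two-terminal graph} is a connected graph $G$ with distinguished vertices $s\neq t$. A \emph{split} is a spanning subgraph with exactly two components, one containing $s$ and the other $t$. Let $S(G;p)$ be the sum in~\eqref{eq:R} taken over splits. The \emph{effective} and \emph{virtual edge interactions} are
\[
y_G(p)=1+(1-p)\frac{S(G;p)}{R(G;p)},\qquad \hat y_G(p)=1+\frac{R(G;p)}{S(G;p)}.
\]
The \emph{series composition} $G_1\bowtie G_2$ glues $t_1$ to $s_2$ and has terminals $s_1,t_2$. The \emph{parallel composition} $G_1\parallel G_2$ glues $s_1$ to $s_2$ and $t_1$ to $t_2$. Let $\Hs_{G_0}$ be the class generated by these operations from $G_0$, taken with either order of its terminals.

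Suppose that $R(G_0;p)+S(G_0;p)\neq0$. Then $p$ lies in the \emph{activity locus} $\mathcal A_{G_0}$ if, for some $G\in\Hs_{G_0}$, the value $\hat y_G(p)$ is finite, non-real and of modulus larger than $1$. It lies in the \emph{density locus} $\mathcal D_{G_0}$ if the values $y_G(p)$, for $G\in\Hs_{G_0}$ with $R(G;p)\ne0$, are dense in $\C$. For real $p$, the loci $\mathcal A^\R_{G_0}$ and $\mathcal D^\R_{G_0}$ instead require $-\infty<\hat y_G(p)<-1$ and density in $\R$, respectively.

The first main theorem of~\cite{BPR25} says that $\mathcal A_{G_0}$, $\mathcal D_{G_0}$ and the corresponding set of zeros have the same closure. We identify the points that occur in these loci, and show that density holds jointly at any finite number of them.

\begin{theorem}\label{thm:loci}
With unions taken over all two-terminal graphs,
\[
\bigcup_{G_0}\mathcal A_{G_0}=\bigcup_{G_0}\mathcal D_{G_0}=\C\setminus\R,
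\qquad
\bigcup_{G_0}\mathcal A^\R_{G_0}=\bigcup_{G_0}\mathcal D^\R_{G_0}=(-1,0).
\]
Moreover, let $p_1,\dots,p_{r+k}$ be distinct, the first $r$ in $(-1,0)$ and the others in the open upper half-plane. Then there is a $G_0$ for which the vectors $(y_G(p_j))_j$, over those $G\in\Hs_{G_0}$ with $R(G;p_j)\neq0$ for all $j$, are dense in $\R^r\times\C^k$.
\end{theorem}

The proof of Theorem~\ref{thm:zeros} does not give small or explicit graphs. We therefore add two concrete statements about zeros outside the disk.

\begin{proposition}\label{prop:explicit}
Join two vertices by $m$ internally disjoint paths of length $\ell$, and add a new vertex joined to every other vertex by $N$ parallel edges. As $\ell,m,N$ vary, the reliability zeros of these graphs accumulate at every point of $\C\setminus\overline\DD$.
\end{proposition}

\begin{proposition}\label{prop:growth}
For all large $n$, some connected graph on at most $n$ vertices has a reliability zero of modulus at least $n^{1/7}$.
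\end{proposition}

\subsection*{The complexity of approximation}
Let $\xi\in\C\setminus\{0\}$. A rational $q$ is a \emph{$0.25$-abs-approximation} of $\xi$ if $e^{-0.25}\le q/|\xi|\le e^{0.25}$. It is a \emph{$0.25$-arg-approximation} if it is within $0.25$ of $\arg\xi$ modulo $2\pi$. Every rational counts as an approximation of $0$. As in~\cite{BPR25}, the problems \textsc{Approx-Abs-Rel}$(p)$ and \textsc{Approx-Arg-Rel}$(p)$ ask for these approximations of $R(G;p)$ on input $G$. Hardness refers to polynomial-time Turing reductions. An \emph{apex graph} is a graph that can be made planar by deleting one vertex.

\begin{theorem}\label{thm:hard}
For every non-real algebraic number $p$, both \textsc{Approx-Abs-Rel}$(p)$ and \textsc{Approx-Arg-Rel}$(p)$ are \textsc{\#P}-hard, even on simple apex graphs.
\end{theorem}

For algebraic $p\in(-1,0)$ both problems are \textsc{\#P}-hard by~\cite{BPR25}. At the remaining real points the cancellations in $R(G;p)$ can be removed, and we obtain a classification.

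\begin{corollary}\label{cor:classification}
Assume that the polynomial hierarchy does not collapse, and let $p$ be algebraic. Then each of the two problems is \textsc{\#P}-hard if and only if $p\in(\C\setminus\R)\cup(-1,0)$.
\end{corollary}

Unlike the hardness result of~\cite{BPR25} inside the disk, Theorem~\ref{thm:hard} is not about planar graphs. We return to this in Section~\ref{sec:remarks}.

\subsection*{Organization and approach}
The reliability polynomial is the $q\to0$ limit of the random cluster model. When $|p|>1$, a large bundle of parallel edges behaves like an edge of the chromatic polynomial. A vertex joined to all others by such bundles therefore shifts $q$ from $0$ to $-1$. At $q=-1$ series composition is multiplicative rather than additive, so long paths produce interactions pointing in all directions.

Theta graphs, and the shift of $q$ by a universal vertex, come from Sokal's proof that chromatic roots are dense~\cite{Sok04}; the shift was used for hardness in~\cite{BHR24}. Our observation is that bundles make these tools available for reliability. The step from activity to density extends the argument of~\cite{BPR25} to several points.

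To obtain exact zeros, we apply joint density at all conjugates of $1/p$. If $p$ were not a zero, the ratios $S(G;p)/R(G;p)$ would then form a group, and an integrality argument rules this out. Chromatic roots have very recently been characterized in~\cite{Chr26}, also by means of two-terminal graphs adapted to the conjugates. We do not use that result.

Section~\ref{sec:prel} collects the graph identities that we need. Theorems~\ref{thm:loci} and~\ref{thm:zeros} are proved in Section~\ref{sec:main}, the two propositions in Section~\ref{sec:two}, and the complexity results in Section~\ref{sec:hard}.

\section{Preliminaries}\label{sec:prel}
\subsection{Graph operations}
We work in the variable $z=1/p$. Put
\[
C_G(z)=z^{|E|}R(G;1/z)=\sum_{A\text{ connected}}(z-1)^{|A|},\qquad
D_G(z)=z^{|E|}S(G;1/z)=\sum_{A\text{ split}}(z-1)^{|A|}.
\]
Wherever the denominators do not vanish, let
\[
b_G=D_G/C_G,\qquad Y_G=1+C_G/D_G.
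\]
Thus $y_G(p)=1+(1-p)b_G(z)$ and $\hat y_G(p)=Y_G(z)$. We write $G^{\parallel n}$ for the parallel composition of $n$ copies of $G$. The graph $H(F)$ arises from $H$ by replacing every edge with a copy of the two-terminal graph $F$. The following identities are standard, see~\cite{BM17,BPR25}.

\begin{lemma}\label{lem:operations}
Let $G_1,G_2,F$ be two-terminal graphs, and write $C_i=C_{G_i}$ and $D_i=D_{G_i}$.
\begin{itemize}
\item[(a)] $C_{G_1\bowtie G_2}=C_1C_2$ and $D_{G_1\bowtie G_2}=C_1D_2+D_1C_2$. So $b$ is additive in series.
\item[(b)] $C_{G_1\parallel G_2}=C_1C_2+C_1D_2+D_1C_2$ and $D_{G_1\parallel G_2}=D_1D_2$. So $Y$ is multiplicative in parallel.
\item[(c)] If $D_F(z)\neq0$ and $w=Y_F(z)$, then $C_{H(F)}(z)=D_F(z)^{|E(H)|}C_H(w)$. If $H$ has terminals, then also $D_{H(F)}(z)=D_F(z)^{|E(H)|}D_H(w)$.
\end{itemize}
\end{lemma}
\begin{proof}
A connected spanning subgraph or a split of the composite graph restricts on each piece to a connected spanning subgraph or a split. A connected piece acts as a present edge and a split piece as an absent edge. Summing over these choices gives each identity.
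\end{proof}

For the path $L_k$ with $k$ edges, with its ends as terminals, we have
\begin{equation}\label{eq:path}
D_{L_k}(z)=k(z-1)^{k-1},\qquad Y_{L_k}(z)=1+\frac{z-1}{k}.
\end{equation}

Let $\T$ be the class of two-terminal graphs $G$ for which $G\parallel K_2$ has treewidth at most $3$. Gluing two graphs along an edge preserves this bound on the treewidth. Hence $\T$ is closed under series composition, parallel composition and $(H,F)\mapsto H(F)$.

Let $\mathcal S$ be the class of simple two-terminal graphs with non-adjacent terminals. It is closed under series and parallel composition, and $H(F)\in\mathcal S$ for every two-terminal graph $H$ and every $F\in\mathcal S$.

\subsection{Real parameters}
The next lemma is known, see~\cite{BC92,JS09,BD20}. We include the proof because we need its recursion again in Section~\ref{sec:hard}.

\begin{lemma}\label{lem:sign}
Give each edge $e$ of a graph $G=(V,E)$ a weight $z_e\in[-1,1]$. Then
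\[
\widetilde C_G:=(-1)^{|V|-1}\sum_{A\text{ connected}}\ \prod_{e\in A}(z_e-1)\ \geq0.
\]
If $G$ is connected, then $C_G$ has no zero in $(-1,1)$. If $G$ is also simple, then $C_G(-1)\neq0$.
\end{lemma}
\begin{proof}
Two parallel edges $e,f$ can be replaced by one edge of weight $z_ez_f$. After doing this exhaustively the graph is simple, and for any edge $e$,
\begin{equation}\label{eq:delcon}
\widetilde C_G=\widetilde C_{G\setminus e}+(1-z_e)\widetilde C_{G/e}.
\end{equation}
An edgeless graph has value $0$ or $1$, so $\widetilde C_G\geq0$ by induction. Repeatedly dropping the last term of~\eqref{eq:delcon} gives $\widetilde C_G\ge\prod_{e\in T}(1-z_e)$ for any spanning tree $T$ of the simplified graph. In the two cases stated, this product is positive.
\end{proof}

\subsection{Cones and theta graphs}
The \emph{cone} $G^{[N]}$ is obtained from $G$ by adding a vertex, the \emph{apex}, joined to every vertex of $G$ by $N$ parallel edges. It keeps the terminals of $G$, if there are any. Let $k(A)$ be the number of components of $(V,A)$, and let
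\[
Z_G(z)=\sum_{A\subseteq E}(z-1)^{|A|}(-1)^{k(A)}.
\]
The value $Z_G(0)$ is the chromatic polynomial of $G$ at $-1$. So by Stanley's theorem~\cite{Sta73},
\begin{equation}\label{eq:stanley}
Z_G(0)=(-1)^{|V|}a(G),
\end{equation}
where $a(G)\geq1$ is the number of acyclic orientations of $G$.

If $G$ has terminals, let $k'(A)$ count the components containing no terminal. Let $P_G(z)$ be the sum of $(z-1)^{|A|}(-1)^{k'(A)}$ over the sets $A$ that connect $s$ to $t$, and let $Q_G(z)$ be the same sum over all other $A$. Then $Z_G=Q_G-P_G$. We put $\eta_G=1+P_G/Q_G$.

\begin{lemma}\label{lem:cone}
The following hold as $N\to\infty$.
\begin{itemize}
\item[(a)] $C_{G^{[N]}}\to Z_G$ locally uniformly on $\DD$.
\item[(b)] If $|z|<1$ and $Q_G(z)\neq0$, then eventually $D_{G^{[N]}}(z)\neq0$, and $Y_{G^{[N]}}(z)\to\eta_G(z)/2$.
\item[(c)] If $|z|>1$ and the terminals of $G$ have equal degrees, then eventually $D_{G^{[N]}}(z)\neq0$, and $|Y_{G^{[N]}}(z)|\to\infty$.
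\end{itemize}
\end{lemma}
\begin{proof}
For $U\subseteq V$, the non-empty sets of edges between $U$ and the apex have total weight $\tau_U=z^{N|U|}-1$. Let $U$ range over the components of $(V,A)$, and let $U_s,U_t$ be the components of the terminals. In a connected subgraph the apex is attached to every $U$. In a split it is attached to every $U$ except for exactly one of $U_s,U_t$. Therefore
\begin{align}
C_{G^{[N]}}(z)&=\sum_{A\subseteq E}(z-1)^{|A|}\prod_U\tau_U,\label{eq:cone}\\
D_{G^{[N]}}(z)&=\sum_{A:\,U_s\neq U_t}(z-1)^{|A|}(\tau_{U_s}+\tau_{U_t})\prod_{U\neq U_s,U_t}\tau_U.\notag
\end{align}
If $|z|<1$, then $\tau_U\to-1$. This gives (a) and $D_{G^{[N]}}(z)\to-2Q_G(z)$, and hence (b).

If $|z|>1$, then $C_{G^{[N]}}(z)=z^{N|V|}(z^{|E|}+o(1))$. The leading terms of the second sum are those in which the unattached component is a single terminal. With $d$ the degree of the terminals, we get $D_{G^{[N]}}(z)=z^{N(|V|-1)}(2z^{|E|-d}+o(1))$. This gives (c).
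\end{proof}

Directly from the definitions, $Q$ and $P+Q$ are multiplicative in parallel, and hence so is $\eta$. For a series composition we have
\begin{equation}\label{eq:PQ}
P=P_1P_2,\qquad Q=P_1Q_2+Q_1P_2-Q_1Q_2,
\end{equation}
where the minus sign accounts for the component of the middle vertex. Thus $P$ and $P-Q$ are multiplicative in series.

A \emph{theta graph} is a graph $\Theta=L_{\ell_1}\parallel\dots\parallel L_{\ell_k}$ with $k\ge1$ and all $\ell_i\geq2$. Its cones lie in $\T$, since $\Theta\parallel K_2$ has treewidth $2$. The real M\"obius transformation
\[
x(z)=\frac{z-2}{z-1}
\]
maps $\DD$ onto the half-plane $\Re x>3/2$. So for $z\in\DD$ and $\ell\ge2$ we have $|1-x(z)^\ell|>5/4$. Using the principal logarithm, we may therefore define
\begin{equation}\label{eq:lambda}
\lambda_\ell(z)=\log\Bigl(1+\frac1{1-x(z)^\ell}\Bigr)=-x(z)^{-\ell}(1+o(1))\qquad(\ell\to\infty).
\end{equation}

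\begin{lemma}\label{lem:theta}
For $z\in\DD$ we have $|Q_\Theta(z)|\geq|z-1|^{|E(\Theta)|}$ and $\eta_\Theta(z)=\exp\bigl(\sum_i\lambda_{\ell_i}(z)\bigr)$.
\end{lemma}
\begin{proof}
A single edge has $P=z-1$ and $P-Q=z-2$. Hence $P_{L_\ell}=(z-1)^\ell$ and $Q_{L_\ell}=(z-1)^\ell(1-x(z)^\ell)$. Now multiply over the paths of $\Theta$.
\end{proof}

\subsection{Positive spans}
Call a finite set $X\subset\C$ \emph{symmetric} if it is closed under complex conjugation. Let $\V_X$ be the space of functions $f\colon X\to\C$ with $f(\bar z)=\overline{f(z)}$. It is a real vector space of dimension $|X|$.

\begin{lemma}\label{lem:span}
Let $\xi\in\V_X$ be injective, with no value in $[0,\infty)$. Let $f_n\in\V_X$ satisfy $f_n(z)/\xi(z)^n\to1$ for all $z\in X$. Then, for any $n_0$, each element of $\V_X$ is a non-negative linear combination of the $f_n$ with $n\geq n_0$.
\end{lemma}
\begin{proof}
Otherwise these $f_n$ lie in a closed half-space. That is, some non-zero $c\in\V_X$ satisfies $\sum_zc(z)f_n(z)\geq0$ for all $n\ge n_0$. Let $\rho$ be the maximum of $|\xi(z)|$ over the $z$ with $c(z)\neq0$. Then
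\[
0\le s_n:=\rho^{-n}\sum_zc(z)f_n(z)=\sum_{|\xi(z)|=\rho}c(z)\bigl(\xi(z)/\rho\bigr)^n+o(1).
\]
The numbers $\xi(z)/\rho$ in the last sum are distinct points of the unit circle, and none equals $1$. So the Ces\`aro means of $s_n$ tend to $0$, while those of $|s_n|^2$ tend to $\sum_{|\xi(z)|=\rho}|c(z)|^2>0$. This is impossible for a bounded non-negative sequence.
\end{proof}

\section{Activity, joint density and exact zeros}\label{sec:main}
\subsection{Activity at finitely many points}
We first find one graph whose virtual edge interaction lies outside the closed unit disk at all the points under consideration.

\begin{proposition}\label{prop:active}
Let $X\subset\C\setminus[-1,\infty)$ be symmetric. There is $G_1\in\T$ such that $D_{G_1}(z)\neq0$ and $|Y_{G_1}(z)|>1$ for all $z\in X$.
\end{proposition}
\begin{proof}
We begin by moving the points off the unit circle. Let $F=K_2\parallel L_k$. By~\eqref{eq:path}, $D_F$ does not vanish on $X$, and $Y_F(z)=z(1+(z-1)/k)$. If $z\in X$ and $|z|\le1$, then $z$ is non-real and $|1+(z-1)/k|<1$ for $k\geq2$. Also $Y_F(z)\to z$ as $k\to\infty$. We can thus fix $k$ so that each point of $Y_F(X)$ either lies outside $\overline\DD$ or is a non-real point of $\DD$.

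Let $X'=Y_F(X)\cap\DD$. We claim that some theta graph $\Theta$ has $|\eta_\Theta|>2$ on $X'$. If $X'$ is empty, any $\Theta$ will do. Otherwise apply Lemma~\ref{lem:span} on $X'$, with $\xi=1/x$ and $f_\ell=-\lambda_\ell$. It shows that the constant function $1$ is a non-negative combination of the $\lambda_\ell$, $\ell\geq2$. Approximate the coefficients by rationals and multiply by a large common denominator. This gives integers $m_\ell\geq0$, finitely many of them non-zero, with $\Re\sum_\ell m_\ell\lambda_\ell>\log2$ on $X'$. By Lemma~\ref{lem:theta}, the theta graph with $m_\ell$ paths of length $\ell$ proves the claim.

By Lemma~\ref{lem:cone}(b,c), for large $N$ the graph $H=\Theta^{[N]}$ satisfies $D_H\neq0$ and $|Y_H|>1$ on all of $Y_F(X)$. By Lemma~\ref{lem:operations}(c), we may take $G_1=H(F)$.
\end{proof}

\subsection{From activity to joint density}
Say that a class $\mathcal F$ of two-terminal graphs is \emph{dense on $X$} if the functions $b_G|_X$, over those $G\in\mathcal F$ for which $C_G$ has no zero in $X$, are dense in $\V_X$.

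\begin{proposition}\label{prop:dense}
Let $X\subset\C\setminus[-1,\infty)$ be symmetric and non-empty. There is $G_0\in\T$ such that $\Hs_{G_0}$ is dense on $X$. Moreover, for every $z\in X$ we have $D_{G_0}(z)\neq0$ and $|Y_{G_0}(z)|>1$, and $Y_{G_0}(z)$ is negative if $z$ is real and non-real otherwise.
\end{proposition}
\begin{proof}
Take $G_1$ from Proposition~\ref{prop:active}, and let $G_0=K_2\parallel G_1^{\parallel m}$. Then $Y_{G_0}(z)=zY_{G_1}(z)^m$. For distinct $z,z'\in X$, the equality $Y_{G_0}(z)=Y_{G_0}(z')$ means that
\[
\bigl(Y_{G_1}(z)/Y_{G_1}(z')\bigr)^m=z'/z\neq1.
\]
If the base on the left is a root of unity, this fails whenever its order divides $m$. Otherwise it holds for at most one $m$. So for $m=j!$ with $j$ large, $Y_{G_0}$ is injective on $X$ and has modulus larger than $1$ there. Injectivity on $\{z,\bar z\}$ shows that non-real points have non-real images. Real points have negative images because $m$ is even.

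Let $f_n\in\V_X$ be the restriction of $b_{G_0^{\parallel n}}=1/(Y_{G_0}^n-1)$. Lemma~\ref{lem:span} applies with $\xi=1/Y_{G_0}$. Given $f\in\V_X$ and $n_0$, Carath\'eodory's theorem for cones lets us write
\[
f=\sum_{i=1}^{|X|}c_if_{n_i},\qquad c_i\geq0,\quad n_i\geq n_0.
\]
Let $G$ be the series composition of $\lfloor c_i\rfloor+1$ copies of $G_0^{\parallel n_i}$ for each $i$. By Lemma~\ref{lem:operations}, $C_G$ has no zero in $X$, and
\[
\|b_G-f\|_\infty\le|X|\sup_{n\geq n_0}\|f_n\|_\infty.
\]
The right side tends to $0$ as $n_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loci}]
The map $p\mapsto1/p$ takes $(\C\setminus\R)\cup(-1,0)$ onto $\C\setminus[-1,\infty)$. So Proposition~\ref{prop:dense} gives the joint density statement and the four inclusions $\supseteq$. Here $R(G_0;p)+S(G_0;p)\neq0$ because $D_{G_0}Y_{G_0}$ does not vanish on $X$.

Interactions at real points are real, so $\mathcal A_{G_0}$ and $\mathcal D_{G_0}$ contain no real number. If $p\in\mathcal D^\R_{G_0}$, then some $G\in\Hs_{G_0}$ has $S(G;p)/R(G;p)\in(-1/2,0)$, and so $p\in\mathcal A^\R_{G_0}$. It remains to exclude $-\infty<\hat y_G(p)<-1$ for real $p\notin(-1,0)$. This is an open condition, so we may assume that $0<p<1$ or $|p|>1$.

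In the first case $\hat y_G(p)>1$. In the second, $z=1/p\in(-1,1)$ and $C_G(z)\neq0$. Adding an edge of weight $-1$ between the terminals changes $C_G(z)$ into
\[
C_G(z)-2\bigl(C_G(z)+D_G(z)\bigr)=-C_G(z)\bigl(1+2b_G(z)\bigr).
\]
By Lemma~\ref{lem:sign} this is zero or has the sign of $C_G(z)$. Hence $b_G(z)\le-1/2$, and so $Y_G(z)\geq-1$.
\end{proof}

For simple graphs we use a result of Buys~\cite[Lemma 2.1]{Buy26}; see also Omar~\cite{Oma26}. It states that if $0<|p|<1$, then $R(K_n;p)\to1$ and $S(K_n;p)/p^{n-1}\to2$ as $n\to\infty$.

\begin{lemma}\label{lem:simple}
Let $X$ be the set of conjugates of an algebraic number, and suppose that $X\cap[-1,\infty)=\emptyset$. Then $\mathcal S$ is dense on $X$.
\end{lemma}
\begin{proof}
Let $F_0$ be $K_n$ with the edge between the terminals removed, so that $K_n=F_0\parallel K_2$. If $X$ has no real point, take $n=3$. Otherwise, the quoted result gives $Y_{F_0}(z)\sim z^{n-2}/2$ for real $z\in X$, and we take $n$ odd and so large that $D_{F_0}(z)\ne0$ and $Y_{F_0}(z)<-1$ at all these points. In either case the integer polynomials $D_{F_0}$ and $C_{F_0}+D_{F_0}$ are non-zero at one point of $X$, and hence at all of them.

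Let $F=F_0\parallel L_k$ with $k\geq2$. Then $F\in\mathcal S$ and $Y_F(z)=Y_{F_0}(z)(1+(z-1)/k)$. If $Y_F(z)=Y_F(z')$ holds for two values of $k$, then comparing coefficients of $1/k$ gives $Y_{F_0}(z)=Y_{F_0}(z')$ and $z=z'$. So for large $k$, the map $Y_F$ is injective on $X$ and is less than $-1$ at the real points. As before, non-real points then have non-real images.

Proposition~\ref{prop:dense} thus applies to $X'=Y_F(X)$. Composition with $Y_F$ is an isomorphism $\V_{X'}\to\V_X$, and it takes $b_H$ to $b_{H(F)}$. Since $H(F)\in\mathcal S$, the lemma follows.
\end{proof}

\subsection{From joint density to zeros}
Integrality enters through the following lemma.

\begin{lemma}\label{lem:arithmetic}
Let $z$ be an algebraic integer that is not a root of unity. Let $\Sigma$ be an additive subgroup of $\Q(z)$ that is closed under squaring and contains $\beta_n=1/(z^n-1)$ for every $n\geq1$. Then $1\in\Sigma$.
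\end{lemma}
\begin{proof}
Expanding $(\alpha+\beta)^2$ shows that
\begin{equation}\label{eq:product}
\alpha,\beta\in\Sigma\quad\Longrightarrow\quad2\alpha\beta\in\Sigma.
\end{equation}
In particular $2^{k-1}\beta_1^k\in\Sigma$ for all $k\geq1$. Dividing the monic equation of $z-1$ by its leading term shows that $1\in\beta_1\ZZ[\beta_1]$. Hence $\beta_1$ is a unit of $\ZZ[\beta_1]$, and $\ZZ[z]\subseteq\ZZ[\beta_1]=\beta_1\ZZ[\beta_1]$. So every element of $\ZZ[z]$ is an integer combination of positive powers of $\beta_1$. As $\ZZ[z]$ is a finitely generated group, there is an integer $c\geq0$ with
\[
2^c\,\ZZ[z]\subseteq\Sigma.
\]

The ring $\ZZ[z]/2\ZZ[z]$ is finite, so some power $z^n$ with $n\geq1$ is idempotent in it. Then $v=z^n-1$ satisfies $v^2\equiv v\pmod{2\ZZ[z]}$. Squaring $c$ times gives
\[
v^{2^{c+1}}=v^{2^c}+2\gamma\qquad\text{for some }\gamma\in2^c\ZZ[z]\subseteq\Sigma.
\]
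Multiplying by $\beta_n^{2^{c+1}}$, we obtain
\[
1=\beta_n^{2^c}+2\gamma\,\beta_n^{2^{c+1}}.
\]
Both terms lie in $\Sigma$, by closure under squaring and by~\eqref{eq:product}.
\end{proof}

\begin{proposition}\label{prop:vanish}
Let $z\neq1$ be an algebraic integer and $X$ its set of conjugates. Let $\mathcal F$ be a class of two-terminal graphs closed under series composition, parallel composition and $G\mapsto K_2\bowtie G$. If $\mathcal F$ is dense on $X$, then $C_G(z)=0$ for some $G\in\mathcal F$.
\end{proposition}
\begin{proof}
Suppose not. Then $\Sigma=\{b_G(z)\mid G\in\mathcal F\}$ is a well-defined subset of $K=\Q(z)$. By Lemma~\ref{lem:operations}(a) it is closed under addition. By Lemma~\ref{lem:operations}(b), $C_{G_1\parallel G_2}=C_{G_1}C_{G_2}(1+b_{G_1}+b_{G_2})$ at $z$, and therefore
\begin{equation}\label{eq:star}
\alpha,\beta\in\Sigma\quad\Longrightarrow\quad1+\alpha+\beta\neq0\ \text{ and }\ \frac{\alpha\beta}{1+\alpha+\beta}\in\Sigma.
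\end{equation}

We claim that $\Sigma$ is a group. The complex embeddings of $K$ identify $K\otimes_\Q\R$ with $\V_X$, sending $b_G(z)$ to $b_G|_X$. So $\Sigma$ is dense in $K\otimes_\Q\R$. Given $\alpha\in\Sigma$, choose a full-dimensional simplex with vertices in $\Sigma$ that has $-\alpha$ in its interior. The barycentric coordinates of $-\alpha$ are positive, and they are rational because all the points involved lie in $K$. Clearing denominators gives $-k\alpha\in\Sigma$ for some integer $k\geq1$. Adding $k-1$ copies of $\alpha$ gives $-\alpha\in\Sigma$, as claimed.

Now~\eqref{eq:star} with $\beta=-\alpha$ shows that $\Sigma$ is closed under squaring. For any $G\in\mathcal F$ we have $\beta_1=1/(z-1)=b_{K_2\bowtie G}(z)-b_G(z)\in\Sigma$. Suppose that $z^n\neq1$ and $\beta_n=1/(z^n-1)\in\Sigma$. Since $1+\beta_1+\beta_n=(z^{n+1}-1)\beta_1\beta_n$, it follows from~\eqref{eq:star} that $z^{n+1}\neq1$ and $\beta_{n+1}\in\Sigma$.

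Thus Lemma~\ref{lem:arithmetic} applies, and $\ZZ\subseteq\Sigma$. But then $\alpha=1$ and $\beta=-2$ contradict~\eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Let $G$ be connected and let $p\ne1$ be a zero of $R(G;p)$. Since $R(G;0)=1$, we have $p\neq0$. So $z=1/p$ is a root of the monic integer polynomial $C_G$. All its conjugates are roots of $C_G$ different from $1$. None lies in $(1,\infty)$, where $C_G$ is positive, and by Lemma~\ref{lem:sign} none lies in $(-1,1)$.

Conversely, let $z$ be an algebraic integer with no conjugate in $(-1,\infty)$. If $z=-1$, it is a root of $C_{K_2\parallel K_2}(z)=z^2-1$. Otherwise its set $X$ of conjugates avoids $[-1,\infty)$. By Proposition~\ref{prop:dense} and Lemma~\ref{lem:simple}, both $\T$ and $\mathcal S$ are dense on $X$. By Proposition~\ref{prop:vanish}, each of them contains a graph $G$ with $C_G(z)=0$, that is, $R(G;1/z)=0$. Finally, $p=1$ is a zero of $R(K_2;p)$.
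\end{proof}

\section{Two propositions on zeros outside the disk}\label{sec:two}
By~\eqref{eq:stanley}, $Z_G$ is never identically zero. So Lemma~\ref{lem:cone}(a) and Hurwitz's theorem show that each zero of $Z_G$ in $\DD$ is a limit of zeros of $C_{G^{[N]}}$. Both proofs combine this with the identity
\begin{equation}\label{eq:Zparallel}
Z_{G^{\parallel m}}=2Q_G^m-(P_G+Q_G)^m,
\end{equation}
which follows from $Z=2Q-(P+Q)$. It shows that $Z_{G^{\parallel m}}$ vanishes wherever $\eta_G^m=2$.

\subsection{An explicit family}
\begin{proof}[Proof of Proposition~\ref{prop:explicit}]
The graphs in question are the cones over $L_\ell^{\parallel m}$. It suffices to show that the solutions of $\eta_{L_\ell}(z)=2^{1/m}$ accumulate at each $z_0\in\DD$. The equation reads
\[
x(z)^\ell=-t_m,\qquad t_m=\frac1{2^{1/m}-1}-1\sim\frac m{\log2}.
\]
Let $\rho=|x(z_0)|>1$ and $m=\lceil\rho^\ell\rceil$. In the variable $x$, the solutions are $\ell$ equally spaced points on a circle about $0$ whose radius tends to $\rho$. So they accumulate at $x(z_0)$.
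\end{proof}

\subsection{Zeros of polynomial size}
\begin{proof}[Proof of Proposition~\ref{prop:growth}]
We construct graphs $H_j$ for which $\eta_{H_j}$ has a large derivative at $0$. By~\eqref{eq:PQ}, if $\eta_G=e^{-\omega}$, then $\eta_{G\bowtie G}=e^{-\varphi(\omega)}$, where
\[
\varphi(\omega)=-\log(1-h),\qquad h=\frac{u^2}{1+2u},\qquad u=1-e^{-\omega}.
\]
For $0<\omega\le1/8$ we have $\varphi(\omega)\le h/(1-h)\le u^2\le1/64$, and
\begin{equation}\label{eq:expand}
\frac{\omega\varphi'(\omega)}{\varphi(\omega)}
=\frac{h/(1-h)}{-\log(1-h)}\cdot\frac{2+2u}{1+2u}\cdot\frac{\omega}{e^\omega-1}
\geq1\cdot\frac95\cdot\frac{15}{16}>\frac53.
\end{equation}
If moreover $\omega\geq7/64$, then $u\geq1/10$ and $\varphi(\omega)\geq h\geq1/120$.

Write $\omega_j(z)=-\log\eta_{H_j}(z)$ near $z=0$. Start with $H_0=L_4$, for which $\omega_0(0)=\log(15/14)<1/8$ and $\omega_0'(0)\neq0$. Let $H_{j+1}=(H_j\bowtie H_j)^{\parallel m_j}$, where $m_j$ is the largest integer with $m_j\varphi(\omega_j(0))\le1/8$. Then $\omega_{j+1}=m_j\varphi(\omega_j)$. For $j\geq1$ the bounds above give $7/64\le\omega_j(0)\le1/8$ and $m_j\le15$. Hence $H_j$ has $O(30^j)$ vertices. By~\eqref{eq:expand}, the ratio $|\omega_j'(0)|/\omega_j(0)$ grows by a factor of at least $5/3$ in each step. So $|\eta_{H_j}'(0)|=\Omega((5/3)^j)$, while $0<\eta_{H_j}(0)<1$.

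By Montel's theorem, the meromorphic functions on $\DD$ that omit the three cube roots of $2$ form a normal family. By Marty's theorem their spherical derivatives at $0$ are bounded. After rescaling, it follows that $\eta_{H_j}^3=2$ at some point of modulus $O((3/5)^j)$. By~\eqref{eq:Zparallel} and Hurwitz's theorem, for large $j$ some cone $J$ over $H_j^{\parallel3}$ has $C_J(z)=0$ with $|z|=O((3/5)^j)$. Here $z\neq0$ by Lemma~\ref{lem:sign}.

Thus a graph with $O(30^j)$ vertices has a reliability zero of modulus $\Omega((5/3)^j)$. The proposition follows because $(5/3)^7>30$.
\end{proof}

\section{Hardness at all non-real parameters}\label{sec:hard}
Vertigan and Welsh~\cite{VW92} showed that computing the number $a(G)$ of acyclic orientations of a planar graph, which is its Tutte polynomial at $(2,0)$, is \textsc{\#P}-hard. We reduce from this problem. We follow the binary search method of Goldberg and Jerrum~\cite{GJ14}, which was adapted to complex parameters in~\cite{GG17,BHR24,BPR25}. In our setting the ratios to be located are positive rationals, so a search on the real line suffices.

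Until the proof of Theorem~\ref{thm:hard} is complete, $p$ is a fixed non-real algebraic number and $z=1/p$.

\subsection{Moving the parameter}
\begin{lemma}\label{lem:move}
There is a series-parallel graph $F\in\mathcal S$ such that $D_F(z)\neq0$ and $w=Y_F(z)$ is a non-real point of $\DD$.
\end{lemma}
\begin{proof}
For large $k\ge2$, the number $w_1=Y_{L_k}(z)$ satisfies $0<|\arg w_1|<\pi/2$. So some power $w_2=w_1^m$ is non-real and has negative real part. Let $F=L_j(L_k^{\parallel m})$. Then $D_F(z)\neq0$ and $Y_F(z)=1+(w_2-1)/j$. This number is non-real, and it lies in $\DD$ for large $j$.
\end{proof}

We fix $F$ and $w$, and abbreviate $x=x(w)$ and $\lambda_\ell=\lambda_\ell(w)$.

\subsection{Exponential density of theta graphs}
\begin{lemma}\label{lem:greedy}
Given rationals $u$ and $\eps>0$, one can construct, in time polynomial in their bit size, a theta graph $\Theta$ with $|\eta_\Theta(w)-u|\le\eps$.
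\end{lemma}
\begin{proof}
Since $x$ is non-real, there is $M$ such that $1,x^{-1},\dots,x^{-M}$ generate $\C$ as a convex cone. By compactness and~\eqref{eq:lambda}, there are $c\in(0,1)$ and $\ell_0\geq2$ such that the following hold for all $\ell\geq\ell_0$:
\begin{itemize}
\item $\frac12|x|^{-\ell}\le|\lambda_\ell|\le2|x|^{-\ell}$;
\item for each $\tau\in\C$, some $k\in\{\ell,\dots,\ell+M\}$ has $\Re(\bar\tau\lambda_k)\geq c|\tau||\lambda_k|$.
\end{itemize}
Given $\tau\neq0$, take the least $\ell\geq\ell_0$ with $2|x|^{-\ell}\le c|\tau|$, and take $k$ as above. Then $c'\min(1,|\tau|)\le|\lambda_k|\le c|\tau|$ for a constant $c'>0$. It follows that $|\tau-\lambda_k|^2\le|\tau|^2-c|\tau||\lambda_k|$, and so
\begin{equation}\label{eq:greedy}
|\tau-\lambda_k|\le|\tau|-\tfrac12cc'\min(1,|\tau|).
\end{equation}

We may assume that $\eps<1$. After moving $u$ by at most $\eps/2$ we have $|u|\geq\eps/2$, and we aim for an error of $\eps/2$. Put $\delta=\eps/(4+4|u|)$.

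Start with one path of length $\ell_0$ and the remainder $\tau=\log u-\lambda_{\ell_0}$, where $\Im\log u\in\{0,\pi\}$. While $|\tau|>\delta$, add a path whose length $k$ satisfies~\eqref{eq:greedy}, and replace $\tau$ by $\tau-\lambda_k$. This stops after $O(|\log u|+\log(1/\delta))$ steps, and all lengths are $O(\log(1/\delta))$. At the end, Lemma~\ref{lem:theta} gives $\eta_\Theta(w)=ue^{-\tau}$, which is within $2\delta|u|\le\eps/2$ of $u$.

In each step we can try all admissible lengths. It suffices to compute the remainders to within a small constant multiple of $\delta$, which affects only the constants. So the running time is polynomial.
\end{proof}

\subsection{Computing ratios}
Let $G$ be a simple planar graph with $n$ vertices and $m$ edges, and let $e$ be an edge. Put $r=a(G)/a(G/e)$. Its numerator and denominator are positive integers of size at most $2^m$.

\begin{lemma}\label{lem:query}
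Given $G$, $e$ and rationals $u$ and $\eps>0$, one can compute in polynomial time a simple apex graph $J$ and a non-zero $\gamma\in\Q(p)$ such that
\[
R(J;p)=\gamma\,a(G/e)\,(r-u+\delta)\qquad\text{for some }\delta\in\C\text{ with }|\delta|\le2\eps.
\]
\end{lemma}
\begin{proof}
Take $\Theta$ from Lemma~\ref{lem:greedy}. Let $G'$ be $G$ with $e$ replaced by $\Theta$, and let $\nu=|V(G')|+|E(G')|$. Let $H$ arise from $G'$ by replacing each edge outside $\Theta$ with $N$ parallel edges. Then $H$ is planar. By~\eqref{eq:cone},
\[
C_{H^{[N]}}(w)=\sum_{A\subseteq E(G')}(w-1)^{|A\cap E(\Theta)|}\,(w^N-1)^{|A\setminus E(\Theta)|}\prod_U\bigl(w^{N|U|}-1\bigr).
\]
Each term has at most $\nu$ factors, all of modulus at most $2$. So replacing every $w^N-1$ and every $w^{N|U|}-1$ by $-1$ changes the sum by at most $\nu4^\nu|w|^N$. Split the new sum according to whether $A\cap E(\Theta)$ connects the ends of $e$. By~\eqref{eq:stanley} and $a(G)=a(G\setminus e)+a(G/e)$, it equals
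\[
Q_\Theta(w)Z_{G\setminus e}(0)+P_\Theta(w)Z_{G/e}(0)=(-1)^nQ_\Theta(w)\,a(G/e)\,\bigl(r-\eta_\Theta(w)\bigr).
\]
By Lemma~\ref{lem:theta}, we can choose $N$ polynomially bounded so that $\nu4^\nu|w|^N\le\eps|Q_\Theta(w)|$.

Let $J=H^{[N]}(F)$. It is simple because $F\in\mathcal S$. Deleting the apex leaves the planar graph $H(F)$ with planar pieces attached at single vertices, so $J$ is an apex graph. By Lemma~\ref{lem:operations}(c), the required identity holds with $\gamma=(-1)^nQ_\Theta(w)S(F;p)^{|E(H^{[N]})|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Assume an oracle for either problem on simple apex graphs. We maintain an interval $[\alpha,\alpha+\Delta]$ containing $r$, starting with $[0,2^m]$. Write $r=\alpha+t\Delta$. To \emph{query} $u$, we apply Lemma~\ref{lem:query} with $\eps=\Delta/1000$, call the oracle on $J$, and correct the answer for the known factor $\gamma$.

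With the oracle for the absolute value, query $u=\alpha-\Delta$ and $u=\alpha+2\Delta$. Both values $R(J;p)$ are non-zero. We obtain estimates of $a(G/e)\Delta(1+t)$ and $a(G/e)\Delta(2-t)$, each correct to within a factor $e^{0.26}$. If the first estimate is at most the second, then $(1+t)/(2-t)\le e^{0.52}<1.7$, and so $t\le8/9$. Otherwise, by symmetry, $t\geq1/9$.

With the oracle for the argument, query the midpoint $u$. Keep the upper three quarters of the interval if the answer is within $\pi/2$ of $0$ modulo $2\pi$, and the lower three quarters otherwise. If $|r-u|\geq\Delta/4$, then $R(J;p)\neq0$ and the answer identifies the sign of $r-u$. If $|r-u|<\Delta/4$, either choice retains $r$.

In both cases the interval shrinks to at most $8/9$ of its length. After $O(m)$ rounds its length is less than $2^{-2m}$. Then $r$ is the only fraction in it with denominator at most $2^m$, and continued fractions recover $r$.

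Now replace $G$ by $G/e$, merge parallel edges, and repeat. Merging does not change the number of acyclic orientations, and an edgeless graph has exactly one. So the product of the ratios found is $a(G)$.
\end{proof}

\subsection{The real line}
\begin{proof}[Proof of Corollary~\ref{cor:classification}]
By Theorem~\ref{thm:hard} and the result of~\cite{BPR25} for $(-1,0)$, only real $p\notin(-1,0)$ remain. We show that both problems can then be solved in randomized polynomial time with an \textsc{NP} oracle. By Toda's theorem~\cite{Tod91}, neither is then \textsc{\#P}-hard unless the polynomial hierarchy collapses. For rational $p$ this is known, see~\cite{GJ14}.

For $p\in[0,1]$ we have $R(G;p)\geq0$, and Guo and Jerrum~\cite{GJ19} give a fully polynomial randomized approximation scheme.

Otherwise $z=1/p\in[-1,1)$. By Lemma~\ref{lem:sign}, $R(G;p)$ is zero or has the sign of $(-1)^{|V|-1}p^{|E|}$, which settles the argument. Unfolding~\eqref{eq:delcon} expresses $|C_G(z)|$ as a sum over the leaves of a binary tree of depth at most $|E|$, each branch of which can be followed in polynomial time. A leaf contributes $0$, or a product of fewer than $|V|$ factors $1-z^k$ with $1\le k\le|E|$. Each factor is either $0$ or lies in $[c,2]$, for a constant $c>0$. Scale the contributions by a power of $2$ with polynomially many bits and round them to integers. Their sum is a \textsc{\#P} function that determines $|C_G(z)|$ to within a factor $1.01$. By Stockmeyer's theorem~\cite{Sto85}, every \textsc{\#P} function can be approximated to within any constant factor in randomized polynomial time with an \textsc{NP} oracle.
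\end{proof}

\begin{remark}
For $p>1$ no oracle is needed. The recent preprints~\cite{NBC26a,NBC26b} give a fully polynomial randomized approximation scheme for the number of no-broken-circuit bases of a matroid. For a connected graph this number is $|C_G(0)|$. The theta graph with path lengths $j+1,\dots,k$ has $Y(0)=j/k$, so by Lemma~\ref{lem:operations}(c) one can approximate $|C_G(j/k)|$ for $0<j<k$. The Tutte polynomial $T_G(1,z)=C_G(z)/(z-1)^{|V|-1}$ has non-negative coefficients and degree at most $|E|$. So it suffices to replace $1/p$ by a nearby fraction $j/k$ with $k=O(|E|)$.
\end{remark}

\section{Concluding remarks}\label{sec:remarks}
We have not settled the planar case. The cone over a theta graph with three or more paths has a $K_{3,3}$ minor, and we do not know whether the reliability zeros of planar graphs are bounded. Nor do we know whether Theorem~\ref{thm:hard} holds for planar graphs at all non-real algebraic points outside $\DD$. Cones are not needed when every conjugate of the algebraic integer $1/p$ lies outside $\overline\DD\cup(1,\infty)$. In that case one can take $G_1=K_2$ in Proposition~\ref{prop:dense}, and Proposition~\ref{prop:vanish} shows that $p$ is a zero for a series-parallel graph.

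By Proposition~\ref{prop:growth} and~\cite{BM17}, the largest modulus of a reliability zero of an $n$-vertex graph lies between $n^{1/7}$ and $n-1$ for large $n$. We have not tried to optimize the exponent, and its true value is open.

Finally, for $p\le-1$ we have ruled out \textsc{\#P}-hardness, unless the polynomial hierarchy collapses. We do not know whether $|R(G;p)|$ can be approximated efficiently there without an \textsc{NP} oracle.

\end{document}
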